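\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\V}{\mathcal V}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Buffon needles: the sharp order]{The sharp order of the Buffon needle probability of the Sierpinski gasket}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Favard length of the $n$th generation of the one-dimensional Sierpinski gasket is comparable to $\log n/n$. The same holds for the four-corner Cantor set. For every strongly separated, non-collinear planar set generated by $L$ homotheties of ratio $1/L$, we obtain the upper bound $C(\log n)^A/n$.
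\end{abstract}
\maketitle

\section{Introduction}

Let $D\subset\R^2$ consist of $L\ge3$ points, not all on a line, and let $\cS=\{\sum_{j\ge1}L^{-j}d_j: d_j\in D\}$. We always assume that the sets $\cS+d$, $d\in D$, are pairwise disjoint. The $n$th generation of $\cS$ is
$$
\cS_n=\bigcup_{w\in D^n}L^{-n}(z_w+\conv\cS),\qquad z_w=\sum_{j=1}^nL^{n-j}w_j .
$$
The vertices of an equilateral triangle give the Sierpinski gasket $\G$, and those of a square give the four-corner set $\K$. The Favard length $\Fav(\cS_n)$ is the mean length of the orthogonal projections of $\cS_n$. It tends to zero by Besicovitch's theorem, and the problem is to find the rate. Replacing the cells by discs of comparable size changes it only by a bounded factor.

Mattila \cite{Mat} proved $\Fav(\cS_n)\ge c/n$. Bateman and Volberg \cite{BaV} raised this to $c\log n/n$ for $\K_n$, and Bond and Volberg \cite{BV1} noted that the argument also covers $\G_n$.

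The first upper bound is due to Peres and Solomyak \cite{PS}, and the first power law, $\Fav(\K_n)\le C_pn^{-p}$ for $p<1/6$, to Nazarov, Peres and Volberg \cite{NPV}. For the gasket, Bond and Volberg obtained $Ce^{-c\sqrt{\log\log n}}$ in \cite{BV1} and then $Cn^{-c}$, with a small $c>0$, in \cite{BV2}. For general constructions with disjoint discs they proved $Ce^{-c\sqrt{\log n}}$ \cite{BV3}. Power laws are known for $L=4$ and for certain product sets \cite{LZ,BLV,Mar}. Very recently Marshall and Uriarte-Tuero \cite{MU} proved $\Fav(\K_n)\le C(\log n)^A/n$ for some constant $A$. Sharp orders, both $1/n$ and $\log n/n$, are known for random models \cite{PS,CSS}.

As in \cite{NPV}, we bound the $L^2$ norm of the projection counting function from below, using Riesz products and Salem's positivity argument. We then deduce that high stacks of cells occur and propagate them by self-similarity. Two further devices that we use appear in \cite{MU}: stopping at the first high stack, and detaching $s$ factors of a Riesz product at the cost of an angular error of about $L^{-s}$.

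Our proof rests on two additional observations. First, the autocorrelation of the counting function, which typically grows linearly at the origin, converges exponentially fast at the offsets between \emph{distinct} cells (Section \ref{fourier}). This makes the stopping time argument lose only one logarithm (Section \ref{comb}). Second, Jensen's inequality bounds the rate of linear growth from below without any arithmetic information on the zeros of the exponential sum (Section \ref{complex}). In Section \ref{sharp} we show that for $\G$ and $\K$ this inequality has room to spare, except near the directions in which the set projects onto an interval. Auxiliary lemmas are collected in Section \ref{lemmas}.

Our main results are the following.

\begin{theorem}\label{main}
There are absolute constants $c,C>0$ such that, for all $n\ge2$,
$$
c\,\frac{\log n}{n}\le\Fav(\G_n)\le C\,\frac{\log n}{n}.
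$$
The same estimates hold for $\K_n$.
\end{theorem}

\begin{theorem}\label{general}
For every $\cS$ as above there are $A,C$ such that $\Fav(\cS_n)\le C(\log n)^A/n$ for all $n\ge2$.
\end{theorem}

\section{The Fourier-analytic part}\label{fourier}

Constants may depend on $D$. We write $e(t)=e^{2\pi it}$ and $\widehat f(\xi)=\int f(t)e(-\xi t)\,dt$. For $u\in[0,1]$ put
$$
\pi_u(x)=x_1+ux_2,\qquad \ell_n(u)=|\pi_u\cS_n|.
$$
Our class of sets is invariant under reflections and dilations. So for Theorem \ref{general} it suffices to bound $\int_0^1\ell_n$, and we may assume that $|\pi_uy|\le2/3$ for all $y\in\cS-\cS$ and $u\in[0,1]$.

For $\K$ we take $D=\{0,1\}^2$, and for $\G$ the affine copy $D=\{(0,0),(0,1),(1,0)\}$. In both cases the Favard length is comparable to $\int_0^1\ell_n$. For $\K$ this follows by symmetry. For $\G$, note also that when $|\theta|\le\pi/6$ the points $0,e^{i\pi/3},1$ project in direction $\theta$ to $\cos\theta\cdot\{0,u,1\}$, with $u=(1+\sqrt3\tan\theta)/2$.

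\subsection{Counting pairs}
Put $c_a(v)=L^{-a}\#\{(w,w')\in D^a\times D^a:z_w-z_{w'}=v\}$ and
$$
P(x)=\sum_{d\in D}e(d\cdot x),\qquad R_a(x)=L^{-a}\prod_{j=0}^{a-1}|P(L^jx)|^2=\sum_vc_a(v)e(v\cdot x).
$$
Let $\V$ be the set of $v\neq0$ with $c_a(v)\ne0$ for some $a$. By separation, $|z_w-z_{w'}|\asymp L^{a-j}$ when $w,w'\in D^a$ first differ in place $j$. Thus $c_a(0)=1$, and a disc of radius $r\ge1$ contains $O(r)$ of the points $z_w$, $w\in D^a$. Hence
\begin{gather}
\sum_vc_a(v)=L^a,\qquad \sum_v\frac{c_a(v)}{1+|v+\lambda|}\lesssim a+1\quad(\lambda\in\R^2),\label{energy}\\
|v|\gtrsim1,\qquad |L^av+v'|\asymp L^a|v|\qquad(v\in\V,\ c_a(v')\neq0).\label{sep}
\end{gather}
We also use the elementary bound
\begin{equation}\label{angle}
|\{u\in[0,1]:|\pi_uy|\le\eta\}|\lesssim\eta/|y|\qquad(y\ne0,\ \eta>0).
\end{equation}

Fix a radial Schwartz function $\chi\ge0$ on $\R^2$ with $\int\chi=1$, positive on the closed unit disc, and with $\widehat\chi$ supported in a small enough disc. Write $\chi_r=r^{-2}\chi(\cdot/r)$. By \eqref{sep},
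\begin{equation}\label{smooth}
R_k*\chi_r=R_a*\chi_r\qquad(k\ge a,\ r\ge L^{-a}).
\end{equation}
In particular $R_k*\chi=1$, so $\int_BR_k\lesssim1$ for all unit discs $B$.

\subsection{The autocorrelation}
Let $\mu$ be the law of $\pi_u\sum L^{-j}d_j$, with independent uniform digits $d_j$. Let $Y$ be the difference of two independent variables with law $\mu$, so that $|Y|\le2/3$. Take $\Lambda(t)=(1-|t|)_+^2$. Then $\widehat\Lambda(\tau/2\pi)=4(\tau-\sin\tau)/\tau^3$. This is positive, and strictly decreasing for $\tau>0$ because $3\sin\tau<\tau(2+\cos\tau)$. Define
$$
F_k(t)=L^k\,\mathbb E\,\Lambda(L^k(t+Y)),\quad G_k=F_{k+1}-F_k,\quad E_k=F_k(0),\quad\rho_k=G_k(0).
$$
All of these depend on $u$. The functions $F_k,G_k$ are supported in $[-2,2]$, are $O(L^k)$, and are $O(L^{2k})$-Lipschitz in $u$. Since $\widehat F_k(\xi)=|\widehat\mu(\xi)|^2\widehat\Lambda(L^{-k}\xi)$, both $\widehat F_k$ and $\widehat G_k$ are nonnegative. Thus $0\le F_k\le E_k$ and $1/9\le E_0\le E_1\le\cdots$.

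Conditioning on the first $a$ digits gives
\begin{equation}\label{rec}
F_{a+k}(t)=\sum_vc_a(v)F_k(L^at+\pi_uv),
\end{equation}
and the same identity holds for $G$. In particular,
\begin{equation}\label{rho}
\rho_j=\sum_{v\ne0}c_1(v)F_j(\pi_uv),\qquad\rho_{j+1}-\rho_j=\sum_{v\ne0}c_1(v)G_j(\pi_uv).
\end{equation}
Also, for $a\ge1$,
\begin{equation}\label{count}
E_a\le\sum_{|\pi_uv|\le2}c_a(v)\le L^a\,\mathbb P\big(|Y|\le\tfrac83L^{-a}\big)\le81LE_{a-1}\le81LE_a .
\end{equation}
Together with \eqref{rec} this gives $E_{a+b}\lesssim E_aE_b$.

\subsection{Convergence away from the diagonal}
Let $\Gamma_h(u)=\|G_h\|_{L^1}$. By \eqref{rec}, $\Gamma_h$ is nonincreasing in $h$. We have $\widehat G_h(L^ht)=L^{-h}R_h(t,ut)\widehat G_0(t)$ and $\widehat G_0(t)\lesssim\min(t^2,t^{-2})$. Plancherel's theorem, the substitution $x=(t,ut)$ and Lemma \ref{flat} give
\begin{equation}\label{Gamma}
\int_0^1\Gamma_h^2\,du\lesssim L^{-h}\int_{\R^2}\frac{R_h(x)^2}{(1+|x|)^5}\,dx\lesssim L^{-c_0h}.
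\end{equation}

\begin{lemma}\label{reg}
Let $U\subset[0,1]$ be measurable, $v\in\V$, $j\ge0$ and $h=\lfloor j/4\rfloor$. Then
$$
\int_U|G_j(\pi_uv)|\,du\lesssim|v|^{-1}\Big(\sup_U\Gamma_h+L^{-h}\Big).
$$
\end{lemma}

\begin{proof}
Put $a=j-h\ge3h$. Then $G_j(\pi_uv)=\sum_{v'}c_a(v')G_h(\pi_uV)$, where $V=L^av+v'$. By \eqref{energy} and \eqref{sep} it suffices to prove
$$
\int_U|G_h(\pi_uV)|\,du\lesssim|V|^{-1}\Big(\sup_U\Gamma_h+L^{2h}/|V|\Big).
$$
This is trivial if $|V|\le4$. Otherwise, if the integrand is nonzero at some $u_0\in U$, then $|V_2|\ge|V|/4$, and the integrand vanishes unless $|u-u_0|\lesssim1/|V|$. Replace the function $G_h$ for the parameter $u$ by the one for $u_0$, with error $O(L^{2h}/|V|)$. Then substitute $t=\pi_uV$.
\end{proof}

Let $U_m$ be the set where $\Gamma_h\le L^{-c_0h/3}$ for all $h\ge\lfloor m/4\rfloor$. Put $T_m(v)=\sum_{j\ge m}|G_j(\pi_uv)|$. By \eqref{Gamma} and Lemma \ref{reg}, there is $c_1>0$ such that
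\begin{equation}\label{tail}
|[0,1]\setminus U_m|\lesssim L^{-c_1m},\qquad\int_{U_m}T_m(v)\,du\lesssim L^{-c_1m}/|v|\quad(v\in\V).
\end{equation}
The sets $U_m$ increase. So by \eqref{rho} the limit $\rho=\lim\rho_j$ exists for almost every $u$, and $\int_{U_m}\sum_{j\ge m}|\rho_j-\rho|\,du\lesssim L^{-c_1m}$. Define
$$
\Xi(u)=\rho^{-1}\sup_{m\ge0}(E_m-m\rho),
$$
with $\Xi=\infty$ if $\rho$ is zero or undefined. Fix an integer $B_0\ge\max(1,4/c_1)$. For $s\ge1$ and $k=B_0s$, Chebyshev's inequality shows that, outside a set of measure $O(L^{-2s})$,
\begin{equation}\label{conv}
\sum_{j\ge k}|\rho_j-\rho|\le L^{-2s},\qquad\text{and hence}\qquad\Xi\le\frac{E_k+1}\rho\le\frac{10E_k}{\rho}.
\end{equation}

\section{Combinatorial part}\label{comb}

\begin{proposition}\label{combprop}
For $n\ge2$ and $u$ outside a set of measure $O(1/n)$,
$$
\ell_n(u)\lesssim\frac{\log n+\Xi(u)}n .
$$
\end{proposition}

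\begin{proof}
Take $m=\lceil C\log n\rceil$ with $C$ large. By \eqref{energy}, \eqref{tail} and \eqref{conv}, outside a set of measure $O(1/n)$ we have
\begin{equation}\label{err}
\sum_{j\ge m}|\rho_j-\rho|\le1,\qquad\sum_{b\le n}\sum_{v\neq0}c_b(v)T_m(v)\le1 .
\end{equation}
Fix such a $u$ with $\Xi<\infty$, and put $\tau=m+E_m/\rho\le2m+\Xi$.

For a word $w$ of length $|w|$, let $M(w)$ be the number of words $w'$ of the same length with $|\pi_u(z_w-z_{w'})|\le2$. Since $|\pi_u(d-d')|\le\frac23(L-1)$, we have $M(wd)\le LM(w)$.

Let $K\ge2$ and $m\le N\le n$. Call $w$ \emph{stopped} if $|w|\le N$, $M(w)\ge K$, and no proper prefix of $w$ has this property. Call $w$ \emph{terminal} if it is stopped, or if it has length $N$ and no stopped prefix. Terminal words satisfy $M(w)\le LK$, and their weights $L^{-|w|}$ add up to $1$. Let $\alpha$ be the total weight of the stopped words. Conditioning as in \eqref{rec} gives
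$$
E_N=\sum_{w\text{ terminal}}L^{-|w|}\sum_{w'\in D^{|w|}}F_{N-|w|}(\pi_u(z_w-z_{w'})).
$$
The inner sum has at most $LK$ nonzero terms. The term $w'=w$ is at most $E_N$ if $w$ is stopped, and equals $E_0\le E_m$ otherwise. Every other term is at most $E_m+T_m(z_w-z_{w'})$. So by \eqref{err},
$$
(1-\alpha)E_N\le LKE_m+1 .
$$
On the other hand, $E_N\ge(N-m)\rho-1$ and $E_m\ge1/9$. Therefore $\alpha\ge1/2$ for $N=N(K):=\lceil C_1K\tau\rceil$, where $C_1$ is a large constant, provided that $N(K)\le n$.

For stopped $w$, let $I_w$ be the $2L^{-|w|}$-neighbourhood of the projection of the cell $L^{-|w|}(z_w+\conv\cS)$. Then $\mu(I_w)\ge KL^{-|w|}\ge K|I_w|/5$. Passing to a subcover of multiplicity two, we get $|\bigcup I_w|\le10/K$. The other terminal cells have total weight at most $1/2$. By self-similarity,
$$
\ell_{l+N(K)}\le10/K+\ell_l/2\qquad(l\ge0).
$$

Take $K_j=40(4/3)^j$. If $\ell_l\le(3/4)^j$ and $N(K_j)\le n$, then $\ell_{l+N(K_j)}\le(3/4)^{j+1}$. Start from $\ell_0\le1$, and let $q\ge0$ be maximal with $\sum_{j<q}N(K_j)\le n$. Then $n\lesssim\tau(4/3)^q$, and so $\ell_n\le(3/4)^q\lesssim\tau/n$.
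\end{proof}

Since $\ell_n\le1$, it follows that for every measurable $U\subset[0,1]$
\begin{equation}\label{master}
\int_U\ell_n\,du\lesssim\frac1n\Big(\log n+\int_U\min(\Xi,n)\,du\Big).
\end{equation}

\section{The complex analytic part}\label{complex}

\begin{proposition}\label{weak}
There is $A_0$ such that, for every large integer $s$, we have $\Xi\le s^{A_0}L^s$ outside a set $Z_s$ with $|Z_s|\le s^{A_0}L^{-s}$.
\end{proposition}

Summing over $s\le\log_Ln$ gives $\int_0^1\min(\Xi,n)\lesssim(\log n)^{2A_0+1}$. So Proposition \ref{weak} and \eqref{master} prove Theorem \ref{general}.

Fix a large $s$ and put $k=B_0s$. Let $\lambda_d=\pi_ud-\min_D\pi_u\ge0$ and
$$
\varphi(z)=\sum_{d\in D}e(\lambda_dz),\qquad\varphi_j(z)=\varphi(L^jz),\qquad\Phi=\prod_{j=-k}^{s-1}\varphi_j .
$$
Then $|\varphi|\le L$ in the upper half-plane, and $|\varphi(t)|=|P(t,ut)|$ for real $t$. Let $\omega_z$ be the Poisson probability measure on $\R$ for the point $z$. Recall that
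\begin{equation}\label{poisson}
\int e(\lambda t)\,d\omega_z=e(\lambda\re z)e^{-2\pi|\lambda|\im z},\qquad\int\log|\varphi_j|\,d\omega_z\ge\log|\varphi_j(z)| .
\end{equation}
Put
$$
x(t)=L^s(t,ut),\qquad W(t)=R_k(x(t)),\qquad\Omega=\{t:s^{-4}\le|t|\le L^k/4\}.
$$
Call $z=t_0+i$ \emph{good} if $|t_0|\le L^k/8$ and $|\varphi_j(z)|\ge1/s$ for all $-k\le j<s$.

\subsection{Reduction to a local inequality}

\begin{lemma}\label{local}
Suppose that $u$ satisfies \eqref{conv}, that $C_2$ is a constant, and that for some $g\ge0$ and all good $z$
\begin{equation}\label{loc}
\int_\Omega|\Phi|^2W\,d\omega_z\ge s^{-C_2}e^g|\Phi(z)|^2 .
\end{equation}
Then, for large $s$,
$$
\Xi\le s^{C_2+10}L^se^{-g-g'},\qquad\text{where}\quad g'=\sum_{j=0}^{s-1}\log\sum_{d\in D}e^{-4\pi\lambda_dL^j}\ge0 .
$$
\end{lemma}

\begin{proof}
By \eqref{rec} and Fourier inversion,
$$
I:=E_{2k+s}-E_{k+s}=\int R_{k+s}(t,ut)|\widehat\mu(t)|^2\big(\widehat\Lambda(L^{-k}t)-\widehat\Lambda(t)\big)\,dt .
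$$
The integrand is nonnegative. On $\Omega$ the last factor is $\gtrsim\min(1,t^2)$, and $|\widehat\mu(L^{-k}t)|^2=\mathbb E\cos(2\pi L^{-k}tY)\ge1/2$. Hence
\begin{equation}\label{I}
I\gtrsim s^{-8}L^{-s-2k}\int_\Omega|\Phi|^2W\,dt .
\end{equation}

Let $\kappa(t_0)=(1-8L^{-k}|t_0|)_+$ and $\mathcal J=\int|\Phi(t_0+i)|^2\kappa(t_0)\,dt_0$. We have $\widehat\kappa\ge0$, and $\widehat\kappa\gtrsim L^k$ on $[-2L^{-k},2L^{-k}]$. Moreover,
$$
|\varphi_j(t_0+i)|^2=\sum_{d,d'}e^{-2\pi L^j(\lambda_d+\lambda_{d'})}e\big(L^j(\lambda_d-\lambda_{d'})t_0\big)
$$
has nonnegative coefficients. So discarding terms can only decrease $\mathcal J$. For $j\ge0$ keep only the terms $d=d'$. For $j<0$ keep all terms; the products of their coefficients are $\gtrsim1$. By \eqref{count},
$$
\mathcal J\gtrsim e^{g'}L^k\sum_vc_k(v)\widehat\kappa(L^{-k}\pi_uv)\gtrsim e^{g'}L^{2k}E_k .
$$

Each $|\varphi_j(t_0+i)|^2$ has constant term at least $1$, so deleting this factor also does not increase $\mathcal J$. Thus the set where $|\varphi_j(t_0+i)|<1/s$ contributes at most $s^{-2}\mathcal J$. It follows that good points carry at least half of $\mathcal J$.

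Now integrate \eqref{loc} against $\kappa(t_0)\,dt_0$ over the good points, using $\int\omega_{t_0+i}\,dt_0=dt$. With \eqref{I} this gives $I\gtrsim s^{-8-C_2}L^{-s}e^{g+g'}E_k$. Finally, \eqref{conv} gives $I\le k\rho+L^{-2s}$ and $\Xi\le10E_k/\rho$, and the lemma follows.
\end{proof}

\subsection{Averaging over the direction}
For $x\in\R^2$ let $d\nu_x(x')=R_k(x')\chi(x-x')\,dx'$. By \eqref{smooth} this is a probability measure with $\int|x-x'|\,d\nu_x\lesssim1$. Put $\widetilde\Theta(x)=\int\Theta\,d\nu_x$. Then
\begin{equation}\label{lip}
|\widetilde\Theta-\Theta|\lesssim\operatorname{Lip}\Theta .
\end{equation}
When a function on $\R^2$ is integrated in $t$, it is evaluated at $x(t)$.

\begin{lemma}\label{avg}
Fix at most $s^C$ functions $\Theta(x)=\sum_\lambda\theta_\lambda e(\lambda\cdot x)$, independent of $u$, each with $\sum|\theta_\lambda|\le s^C$. For $u$ outside a set of measure $s^{C'}L^{-s}$, all of them satisfy
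$$
\Big|\int\Theta W\,d\omega_z-\int\widetilde\Theta\,d\omega_z\Big|\le s^{-3}\qquad\text{whenever }\im z\ge s^{-4}.
$$
\end{lemma}

\begin{proof}
We have $\widetilde\Theta=(\Theta R_k)*\chi$. By \eqref{poisson}, the left side is at most
$$
\sum_{\lambda,v}|\theta_\lambda|\,c_k(v)\,|1-\widehat\chi(\lambda+v)|\exp\big(-2\pi s^{-4}L^s|\pi_u(\lambda+v)|\big).
$$
This does not depend on $z$. Use \eqref{angle}, the bound $|1-\widehat\chi(y)|\lesssim|y|/(1+|y|)$, and \eqref{energy}. They show that its integral in $u$ is $O(s^{C+4}kL^{-s})$. Now apply Chebyshev's inequality.
\end{proof}

\subsection{The set of small values}\label{ssv}
Let $s_1=s-\lceil(20L+3)\log_Ls\rceil$. Put $\delta_j=s^{-20L}$ for $j<s_1$ and $\delta_j=s^{-A_1}$ for $j\ge s_1$, where $A_1$ is a large constant. For $-k\le j<s$ define
$$
P_j(x)=P(L^{j-s}x),\qquad H_j=\log(|P_j|^2+\delta_j^2),\qquad b_j=\frac{\delta_j^2}{|P_j|^2+\delta_j^2}.
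$$
Note that $|P_j(x(t))|=|\varphi_j(t)|$. Each of $H_j,b_j$ is a linear map into $\mathbb T^L$ followed by a function with $C^L$ norm at most $s^C$. So Lemma \ref{avg} applies to the family $1,H_j,b_j$.

Let $Z_s$ consist of the exceptional set for this family, the exceptional set in \eqref{conv}, and all $u$ with $|\pi_u(d-d')|\le L^{1-s_1}$ for some $d\neq d'$. Then $|Z_s|\le s^CL^{-s}$.

\begin{lemma}\label{jensen}
There is $C_2$ such that, for $u\notin Z_s$ and good $z$,
$$
\int_\Omega|\Phi|^2W\,d\omega_z\ge s^{-C_2}\exp\int\log|\Phi|^2\,d\omega_z .
$$
\end{lemma}

\begin{proof}
Let $\sigma=W\omega_z$. Lemma \ref{avg} for $\Theta=1$ gives $\sigma(\R)=1+O(s^{-3})$. Applied at other points of the half-plane, it also gives $\int_JW\lesssim|J|$ for every interval $J$ with $|J|\ge s^{-4}$. Hence $\sigma(\R\setminus\Omega)\lesssim s^{-4}$.

\emph{Indices $j<s_1$.} The Lipschitz constants of $H_j$ and $b_j$ are $O(L^{j-s}/\delta_j)=O(s^{-3}L^{j-s_1})$. By Lemma \ref{avg} and \eqref{lip}, their integrals against $\sigma$ and against $\omega_z$ differ by $O(s^{-3})$. Also $b_j\le H_j-\log|\varphi_j|^2\lesssim(\delta_j/|\varphi_j|)^{1/(4L)}$. So Lemma \ref{turan} gives
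\begin{equation}\label{trunc}
0\le\int b_j\,d\omega_z\le\int(H_j-\log|\varphi_j|^2)\,d\omega_z\lesssim s^{-3}.
\end{equation}
Therefore $\int b_j\,d\sigma\lesssim s^{-3}$ and $\int H_j\,d\sigma\ge\int\log|\varphi_j|^2\,d\omega_z-O(s^{-3})$.

\emph{Indices $j\ge s_1$.} By Lemma \ref{frost}(a), $\widetilde b_j\lesssim\delta_j+L^{s-s_1}\delta_j^{c_2/2}\lesssim s^{-3}$ if $A_1$ is large. So again $\int b_j\,d\sigma\lesssim s^{-3}$. By Lemma \ref{frost}(b), $\widetilde H_j\ge-C(1+\log^-|P_j|)$. Since $u\notin Z_s$, we have $|\varphi_j(z)-1|\le Le^{-2\pi L}\le1/2$. Thus $\int\log^-|\varphi_j|\,d\omega_z\le\log2L$ by \eqref{poisson}, and
$$
\int H_j\,d\sigma\ge-C\ge\int\log|\varphi_j|^2\,d\omega_z-C' .
$$
There are only $O(\log s)$ such indices.

Let $\Omega'=\Omega\cap\{\sum_jb_j\le1/2\}$. Since $|\varphi_j|^2=(1-b_j)e^{H_j}$, we obtain
\begin{equation}\label{Omega}
\sigma(\R\setminus\Omega')\lesssim s^{-2},\qquad|\Phi|^2\ge\tfrac12\exp\sum_jH_j\quad\text{on }\Omega' .
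\end{equation}
As $\sum_j|H_j|\lesssim s\log s$, the $\sigma$-average of $\sum H_j$ over $\Omega'$ is
$$
\int\sum_jH_j\,d\sigma+o(1)\ge\int\log|\Phi|^2\,d\omega_z-C\log s .
$$
Jensen's inequality on $\Omega'$ finishes the proof.
\end{proof}

By \eqref{poisson} and Lemma \ref{jensen}, inequality \eqref{loc} holds with $g=0$. Lemma \ref{local} now proves Proposition \ref{weak}.

\section{The gasket and the four-corner set}\label{sharp}

In this section $\cS$ is $\G$ or $\K$. For $\G$ we have $\ell_n(u)=\ell_n(1-u)$, and we put $U=[0,1/2]$.

For $\K$ we put $U=[1/4,1]$, following \cite{MU}. Write $\K_n=C_n\times C_n$. The set $C_n$ consists of $2^h$ translates of $4^{-h}C_{n-h}$, so $\ell_n(4^{-h}u)\le2^{-h}\ell_{n-h}(u)$. We use this for $h\le n/2$, and $\ell_n\le1$ for the remaining directions.

In both cases, by \eqref{master}, the upper bound in Theorem \ref{main} follows from
\begin{equation}\label{goal}
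\int_{U\cap J_a}\Xi\,du\lesssim1\quad(a\ge0),\qquad J_a=\{u:\tfrac12L^{-a-1}<|u-\tfrac12|\le\tfrac12L^{-a}\}.
\end{equation}
Indeed, there are $O(\log n)$ indices with $L^a\le n$, and the other sets $J_a$ have total measure $O(1/n)$.

\subsection{Directions near the tiling direction}

\begin{lemma}\label{near}
For large $a$ we have $E_{B_0a}\lesssim1$ on $J_a$. Moreover, $\Xi\lesssim L^a$ on $J_a$ outside a set of measure $O(L^{-1.05a})$.
\end{lemma}

\begin{proof}
Put $b=\lfloor a/3\rfloor$ and $k=B_0a$. We have $\pi_{1/2}D=\frac12\{0,\dots,L-1\}$. So at $u=1/2$ the measure $\mu$ is uniform on $[0,1/2]$, and $Y$ has density $f(t)=2(1-2|t|)_+$. By the Lipschitz bound in $u$,
$$
F_l=\tfrac23f+O(L^{-l})\qquad(u\in J_a,\ l\le b+1).
$$
In particular $E_b\lesssim1$, and $E_k\lesssim1$ by submultiplicativity. By monotonicity we also get $\Gamma_h\lesssim L^{-\min(h,b)}$ on $J_a$ for all $h$.

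Work on one of the two components of $J_a$. Let $v$ be $(0,1)$ or $(1,-1)$, chosen so that $\pi_uv=\frac12-|u-\frac12|$. Let $d^*$ be $(1,0)$ for $\G$ and $(1,1)$ for $\K$, and put $\beta=\pi_ud^*/(L-1)=\frac12+O(L^{-a})$. Direct computation gives $\beta-\pi_uv=\gamma|u-\frac12|$ with $\gamma\in\{\frac23,1,\frac43\}$. Thus the vector
$$
V=L^av-\tfrac{L^a-1}{L-1}\,d^*\in\V
$$
satisfies $|V|\asymp L^a$ and $\pi_uV=\beta-\gamma L^a|u-\frac12|\in[-0.45,0.45]$. Consequently $F_b(\pi_uV)\ge1/8$. By Lemma \ref{reg},
$$
\int_{J_a}\sum_{b\le j<k}|G_j(\pi_uV)|\,du\lesssim aL^{-a-b/4}\lesssim L^{-1.05a}.
$$
So $F_k(\pi_uV)\ge1/9$ outside a set of the permitted measure. Keeping one term in \eqref{rho} and one in \eqref{rec}, we get
$$
\rho_{a+k}\ge L^{-a-1}F_k(\pi_uV)\gtrsim L^{-a}.
$$
Now \eqref{conv} with $s=a$ gives $\rho\gtrsim L^{-a}$ and $\Xi\lesssim L^a$, outside a further set of measure $O(L^{-2a})$.
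\end{proof}

\subsection{A gain in Jensen's inequality}

\begin{proposition}\label{gain}
One can enlarge $Z_s$, keeping $|Z_s|\le s^CL^{-s}$, so that for all large $s$ and all $a$ with $s\ge1.05a$,
$$
\Xi\le L^s\exp(-s^{1/5})\qquad\text{on }(U\cap J_a)\setminus Z_s .
$$
\end{proposition}

\begin{proof}[Proof for $\G$]
We adapt Smyth's argument for nonreciprocal polynomials \cite{Sm}. Here $\varphi(z)=1+e(uz)+e(z)$. Put $\varphi^*(z)=1+e((1-u)z)+e(z)$, which has the same modulus on $\R$.

Let $C_3$ be large and $\eta=e^{-2\pi C_3}$. Suppose that $y=\im\zeta$ satisfies $uy\ge C_3$ and $(1-2u)y\ge C_3$. Then $\varphi(\zeta)$ and $\varphi^*(\zeta)$ are $1+O(\eta)$. Factor $\varphi=\mathcal I\mathcal O$ and $\varphi^*=\mathcal I^*\mathcal O$, with $\mathcal I,\mathcal I^*$ inner and with a common outer factor $\mathcal O$ normalized by
$$
\mathcal O(\zeta)=M:=\exp\int\log|\varphi|\,d\omega_\zeta\ge|\varphi(\zeta)| .
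$$
In $L^2(\omega_\zeta)$ we have $\|\mathcal I-1\|^2=2-2\re\mathcal I(\zeta)=2-2/M+O(\eta)$, and likewise for $\mathcal I^*$. Since $|\mathcal O|\le3$,
$$
2-2\eta\le\|\varphi-\varphi^*\|^2\le9\|\mathcal I-\mathcal I^*\|^2\le36\big(2-2/M+O(\eta)\big).
$$
Fixing $C_3$ large enough, we obtain $M\ge1.02\,|\varphi(\zeta)|$.

For all but $a+O(1)$ of the indices $0\le j<s$ we have $(1-2u)3^j\ge C_3$. Take such a $j$. If $u3^j\ge C_3$, the above with $\zeta=3^jz$ improves \eqref{poisson} by $\log1.02$. By Lemma \ref{jensen}, this adds a positive constant to $g$. If $u3^j<C_3$, the index $j$ adds at least $\log(1+e^{-4\pi C_3})$ to $g'$. Thus Lemma \ref{local} applies with $g+g'\gtrsim s-a-O(1)\gtrsim s$.
\end{proof}

\begin{proof}[Proof for $\K$]
Now $\varphi(z)=(1+e(z))(1+e(uz))$ has only real zeros, and the gain comes instead from the fluctuations of $\log|\Phi|$. Put
$$
\mathcal N=\mathbb Z\cap[0.97s,0.98s],\qquad\xi(x)=\sum_{j\in\mathcal N}\cos(2\pi4^{j-s}x_1),\qquad S=\sum_{-k\le j<s_1}H_j .
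$$
Add $\xi$, $\xi^4$ and $\xi S$ to the family used to define $Z_s$. Fix a good $z=t_0+i$. We claim that
\begin{equation}\label{cov}
\int\xi S\,d\omega_z\gtrsim s .
\end{equation}

By \eqref{trunc} we may replace $S$ by $S_0=\sum_{-k\le m<s_1}\log|\varphi_m|^2$. Write $\psi(\lambda)=e(\lambda t_0)e^{-2\pi|\lambda|}$. For $j\in\mathcal N$, the Fourier series of $\log|1+e(\cdot)|^2$ gives
$$
\int\cos(2\pi4^jt)S_0\,d\omega_z=\re\big(Q_j(1)+Q_j(u)\big),
$$
$$
Q_j(u)=\sum_{-k\le m<s_1}\ \sum_{q\ne0}\frac{(-1)^{q+1}}{|q|}\,\psi(4^mqu-4^j).
$$
Fix a large constant $m_0$, and call a quantity \emph{negligible} if it is $O(4^{-m_0})+o(1)$ as $s\to\infty$.

The terms with $|4^mqu-4^j|>s^2$ have negligible sum. In the other terms $m\le j+1$ and $q\asymp4^{j-m}$, and those with a given $m$ contribute $O(4^{m-j}+s^24^{-j})$. So only terms with $j-m_0\le m\le j+1$ matter. If there are none, $Q_j(u)$ is negligible.

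Otherwise, the fractions $4^{j-m}/q$ of these terms have bounded height and lie within $s^24^{m_0-j}$ of $u$. So they all equal one number $r=4^l/q_0$, where $4\nmid q_0$ and $l\ge-1$. The terms in question have $q=4^\nu q_0$ and $m=j-l-\nu$ with $\nu\ge0$. In all of them the argument of $\psi$ is $\tau_j=4^j(u/r-1)$. Up to a negligible error,
$$
Q_j(u)=\psi(\tau_j)\Big(\frac{(-1)^{q_0+1}}{q_0}-\frac1{3q_0}\Big),\qquad\text{and in particular}\qquad Q_j(1)=\frac23 .
$$
There are three cases.
\begin{itemize}
\item If $q_0\ge3$, the bracket has modulus at most $4/9$.
\item If $q_0=2$, then $r=1/2$. This is impossible, since $u\in J_a$, $a\le s/1.05$ and $j\ge0.97s$.
\item If $q_0=1$, then $r\in\{1/4,1\}$ and $\re(Q_j(1)+Q_j(u))=\frac23(1+\re\psi(\tau_j))\ge0$. This is at least $1/15$ unless $\cos(2\pi\tau_jt_0)<-0.9$. The latter cannot happen for two consecutive $j$, because $\tau_{j+1}=4\tau_j$.
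\end{itemize}
Summing over $j\in\mathcal N$ proves \eqref{cov}.

Put $\bar S=\int S\,d\omega_z$ and $\sigma=W\omega_z$. By \eqref{poisson}, $\int\xi\,d\omega_z=O(s^{-3})$. Also $\int\xi^4\,d\omega_z\lesssim s^2$, since $\xi(x(t))$ is a lacunary sum of period $1$ and the periodization of $\omega_z$ has bounded density. The Lipschitz constants of $\xi$ and $\xi^4$ are exponentially small, and those of $S$ and $\xi S$ are $O(s^{-2})$. So Lemma \ref{avg} and \eqref{lip} give
$$
\int(S-\bar S)\,d\sigma=o(1),\qquad\int\xi(S-\bar S)\,d\sigma\gtrsim s,\qquad\int\xi^4\,d\sigma\lesssim s^2 .
$$
Since $|S-\bar S|\lesssim s\log s$, H\"older's inequality yields $\int|S-\bar S|\,d\sigma\gtrsim(s/\log s)^{1/3}$. By the first relation and \eqref{Omega}, the same lower bound holds for $\int_{\Omega'}(S-\bar S)_+\,d\sigma$. Jensen's inequality then gives
$$
\int_{\Omega'}e^{S-\bar S}\,d\sigma\ge\int_{\Omega'}\big(e^{(S-\bar S)_+}-1\big)\,d\sigma\ge\exp(s^{1/4}).
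$$
Finally, $\sum_{j\ge s_1}H_j\ge-C\log^2s$, and $\bar S\ge\log|\Phi(z)|^2-C\log s$ by \eqref{poisson}. Hence \eqref{Omega} gives \eqref{loc} with $g=s^{1/4}-C\log^2s$, and Lemma \ref{local} applies.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $s_0$ be the larger of $\lceil1.05a\rceil$ and a large constant. By Lemma \ref{near}, $\Xi\lesssim L^a$ on $U\cap J_a$ outside a set $N_a$ of measure $O(L^{-s_0})$. For bounded $a$ we simply take $N_a=U\cap J_a$.

For almost every $u\in N_a$ there is a first $s\ge s_0$ with $u\notin Z_s$. The points with a given value of $s$ form a set of measure $O(s^CL^{-s})$. By Proposition \ref{gain},
$$
\int_{U\cap J_a}\Xi\,du\lesssim L^a|J_a|+\sum_ss^C\exp(-s^{1/5})\lesssim1 .
$$
This is \eqref{goal}, and the upper bound follows.

For completeness we give the lower bound, by the method of \cite{BaV}. Let $a$ be large and $j\ge a$. By \eqref{rho} and \eqref{rec},
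$$
\rho_j=L^{-a-1}\sum F_{j-a}(\pi_uV),
$$
where $V=z_w-z_{w'}$ and the sum is over $w,w'\in D^{a+1}$ with $w_1\ne w'_1$. A term can be nonzero somewhere on $J_a$ only if $|\pi_{1/2}V|\lesssim1$. The numbers $2\pi_{1/2}z_w$ run once through $0,\dots,L^{a+1}-1$, and $w_1$ determines the leading digit. So there are only $O(1)$ such terms.

By \eqref{angle}, applied to $V+y$ with $y\in\cS-\cS$, each of these terms has integral $O(L^{-a})$ in $u$. Since $E_a\lesssim1$ on $J_a$, we get $\int_{J_a}E_n\lesssim nL^{-2a}$ whenever $L^a\le n$. The Cauchy--Schwarz inequality for the counting function, with \eqref{count}, gives $\ell_n\gtrsim1/E_n$. Hence
$$
\int_{J_a}\ell_n\gtrsim|J_a|^2\Big/\int_{J_a}E_n\gtrsim\frac1n .
$$
Summing over the $\asymp\log n$ admissible values of $a$ completes the proof. \qed

\section{Some standard lemmas}\label{lemmas}

\subsection{An $L^2$ bound for the Riesz product}
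The following argument is of Erd\H os--Kahane type.

\begin{lemma}\label{flat}
There is $c_0\in(0,1)$ such that $\int_BR_a^2\lesssim L^{(1-c_0)a}$ for all $a$ and all unit discs $B$.
\end{lemma}

\begin{proof}
After an affine change of coordinates, $D$ contains $(0,0),(1,0),(0,1)$. Then
$$
|P|/L\le\psi:=\big(L-3+|1+e(x_1)+e(x_2)|\big)/L .
$$
As a function on $\mathbb T^2$, $\psi$ is less than $1$ except at $0$. A point has $L^2$ preimages under multiplication by $L$, and all but at most one of them are at distance at least $1/(2L)$ from $0$. So for a large $p>4$, the mean of $\psi^p$ over these preimages is at most some $\theta<1/L$.

Put $\Pi=\prod_{j<a}|P(L^jx)|/L$. Iterating the last bound gives $\int_B\Pi^p\lesssim\theta^a$. Also $\int_B\Pi^2=L^{-a}\int_BR_a\lesssim L^{-a}$. By H\"older's inequality, $\int_B\Pi^4\lesssim L^{-(1+c_0)a}$. It remains to note that $R_a=L^a\Pi^2$.
\end{proof}

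\subsection{Small values on the line}
Nazarov's form of Tur\'an's lemma \cite{Na} states the following. If $f$ is a linear combination of $L$ exponentials $e(\lambda t)$ with real $\lambda$, if $J$ is an interval, and if $E\subset J$ has positive measure, then
$$
\sup_J|f|\le(C|J|/|E|)^{L-1}\sup_E|f| .
$$

\begin{lemma}\label{turan}
If $\im z=1$ and $|\varphi_j(z)|\ge1/s$, then $\int|\varphi_j|^{-1/(4L)}\,d\omega_z\lesssim s^2$.
\end{lemma}

\begin{proof}
Let $\e\le1/s$ and $M=4Ls(s\e)^{-1/(2L)}$, and put $J=[\re z-M,\re z+M]$. Then $\omega_z(\R\setminus J)\le1/M$, so the Poisson formula gives $\sup_J|\varphi_j|\ge1/(2s)$. By Nazarov's theorem,
$$
\omega_z\{|\varphi_j|<\e\}\lesssim1/M+M(s\e)^{1/L}\lesssim s^2\e^{1/(2L)} .
$$
This bound is trivial for $\e>1/s$. Integrating in $\e$ proves the lemma.
\end{proof}

\subsection{Small values in the plane}

\begin{lemma}\label{frost}
There is $c_2\in(0,1)$ such that, uniformly in $x\in\R^2$, $k,q\ge0$ and $\e>0$,
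\begin{enumerate}
\item[(a)] $\nu_x\{|P(L^{-q}\,\cdot)|<\e\}\lesssim L^q\e^{c_2}$;
\item[(b)] $\int\log^-|P(L^{-q}\,\cdot)|\,d\nu_x\lesssim1+\log^-|P(L^{-q}x)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $\chi$ decays rapidly, it suffices to bound the integral of $R_k$ over the part of the set lying in a unit disc $B$. We may assume that $\e$ is small. Rotate so that the points of $D$ have distinct first coordinates. By the Vandermonde determinant, $\max_{m<L}|\partial_1^mP|\gtrsim1$ everywhere.

Let $M=4/c_0$. If $|P(y)|<\e$, then there is $m\le L-2$ such that
$$
|f(y)|<r,\quad|\partial_1f(y)|\ge r^{1/M},\qquad\text{where }f=\partial_1^mP,\ r=\e^{M^{-m}} .
$$
Fix $m$. Let $E$ be the set of $x'\in B$ for which $y=L^{-q}x'$ satisfies these inequalities, and let $E'$ be its $r$-neighbourhood. On $L^{-q}E'$ we have $|f|\lesssim r$ and $|\partial_1f|\ge r^{1/M}/2$. The second derivatives of $f$ are bounded, so such points occupy length $O(r^{1-1/M})$ in any horizontal segment of length $cr^{1/M}$. Hence $|E'|\lesssim L^{2q}r^{1-2/M}$.

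Choose $a$ with $L^{-a}\le r<L^{1-a}$. By \eqref{smooth}, the Cauchy--Schwarz inequality and Lemma \ref{flat},
$$
\int_ER_k\lesssim\int_{E'}R_k*\chi_r=\int_{E'}R_{\min(a,k)}*\chi_r\lesssim|E'|^{1/2}r^{-(1-c_0)/2}\lesssim L^qr^{c_0/4}.
$$
Summing over $m$ proves (a).

(b) Let $\eta=\min(1,|P(L^{-q}x)|)$, which we may assume positive, and let $\e\le\eta/2$. Every point of the set in (a) is at distance $\gtrsim\eta L^q$ from $x$. So the set has $\nu_x$-measure $O(L^{-q}/\eta)$. Taking the geometric mean with (a) gives the bound $O(\eta^{-1}\e^{c_2/2})$, which also holds trivially for $\e>\eta/2$. Now integrate $\min(1,C\eta^{-1}\e^{c_2/2})$ against $d\e/\e$ over $(0,1)$.
\end{proof}

\section{Discussion}

Theorem \ref{main} determines the order of decay for $\G$ and $\K$, but it does not show that $n\Fav(\G_n)/\log n$ has a limit.

In Theorem \ref{general} the power of $n$ is optimal by \cite{Mat}. We have not proved that one can take $A=1$ in general. By \eqref{master}, this would follow from the bound $\int_0^1\min(\Xi,n)\,du\lesssim\log n$.

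For individual directions the extra logarithms disappear. By Proposition \ref{weak}, $\Xi<\infty$ almost everywhere. Applying Proposition \ref{combprop} and the Borel--Cantelli lemma along powers of two, we find that for every $\cS$ and almost every direction the projection of $\cS_n$ has length $O(\log n/n)$.

\begin{thebibliography}{99}
\bibitem{BaV} M. Bateman, A. Volberg, \emph{An estimate from below for the Buffon needle probability of the four-corner Cantor set}, Math. Res. Lett. \textbf{17} (2010), 959--967.
\bibitem{BLV} M. Bond, I. \L aba, A. Volberg, \emph{Buffon's needle estimates for rational product Cantor sets}, Amer. J. Math. \textbf{136} (2014), 357--391.
\bibitem{BV1} M. Bond, A. Volberg, \emph{Buffon needles landing near Sierpinski gasket}, arXiv:0905.0207.
\bibitem{BV2} M. Bond, A. Volberg, \emph{The power law for Buffon's needle landing near the Sierpinski gasket}, arXiv:0911.0233.
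\bibitem{BV3} M. Bond, A. Volberg, \emph{Buffon's needle landing near Besicovitch irregular self-similar sets}, arXiv:0912.5111.
\bibitem{CSS} A. Chang, P. Shmerkin, V. Suomala, \emph{Sharp Favard length of random Cantor sets}, 2026.
\bibitem{LZ} I. \L aba, K. Zhai, \emph{The Favard length of product Cantor sets}, Bull. London Math. Soc. \textbf{42} (2010), 997--1009.
\bibitem{Mar} C. Marshall, \emph{Improved power laws for the Favard length problem in all dimensions}, arXiv:2509.02882.
\bibitem{MU} C. Marshall, I. Uriarte-Tuero, \emph{The Favard length of the four-corner Cantor set}, arXiv:2612.32861.
\bibitem{Mat} P. Mattila, \emph{Orthogonal projections, Riesz capacities, and Minkowski content}, Indiana Univ. Math. J. \textbf{39} (1990), 185--198.
\bibitem{Na} F. Nazarov, \emph{Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type}, St. Petersburg Math. J. \textbf{5} (1994), 663--717.
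\bibitem{NPV} F. Nazarov, Y. Peres, A. Volberg, \emph{The power law for the Buffon needle probability of the four-corner Cantor set}, Algebra i Analiz \textbf{22} (2010), 82--97.
\bibitem{PS} Y. Peres, B. Solomyak, \emph{How likely is Buffon's needle to fall near a planar Cantor set?}, Pacific J. Math. \textbf{204} (2002), 473--496.
\bibitem{Sm} C. J. Smyth, \emph{On the product of the conjugates outside the unit circle of an algebraic integer}, Bull. London Math. Soc. \textbf{3} (1971), 169--175.
\end{thebibliography}

\end{document}
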